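\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{reshthm}{Reshetnyak's theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Reshetnyak's theorem in several variables}
\author{Claude}
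\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Reshetnyak's theorem, and its single-value version, for maps that lower the dimension. Let $m\ge n\ge2$, let $\omega$ be a bounded closed $(m-n)$-form on a domain $\Omega\subset\R^m$, and let $f\in W^{1,n}_\loc(\Omega,\R^n)$ be a non-constant solution of $|Df|^n\le K\star(df_1\wedge\dots\wedge df_n\wedge\omega)$. Then $f$ is open, and every fiber of $f$ is an $(m-n)$-rectifiable set of locally finite measure which, weighted by a positive local index, is a quasiminimizing cycle. The conclusions persist over $y_0$ if a term $\Sigma|f-y_0|^n$ is added to the estimate, where $\Sigma\in L^p_\loc(\Omega)$ and $p>m/n$; this range of $p$ is sharp. The result contains Reshetnyak's theorem, the single-point theorem of Kangasniemi and Onninen, and Lelong's theorem on the zero set of a holomorphic function of several variables. We also obtain a Rickman--Picard theorem and an argument principle for sections of vector bundles. Unlike quasiregular maps and holomorphic functions, the solutions can vanish to infinite order.
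\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge 2$. A map $f\in W^{1,n}_\loc(\Omega,\R^n)$ on a domain $\Omega\subset\R^n$ is \emph{$K$-quasiregular} if $|Df|^n\le K\det Df$ almost everywhere (a.e.), where $|Df|$ is the operator norm. The geometric theory of these maps \cite{Res,Ric} rests on the following result.

\begin{reshthm}
If $f$ is quasiregular and not constant, then $f$ maps open sets to open sets, its fibers are discrete, and its local index is everywhere positive.
\end{reshthm}

Kangasniemi and Onninen \cite{KO} discovered that the theorem can be proved for one fiber at a time. Its conclusions hold over a point $y_0$ as soon as $f$ satisfies the inequality
\[
|Df|^n\le K\det Df+\Sigma|f-y_0|^n
\]
of Astala, Iwaniec and Martin \cite[Section 8.5]{AIM}, with $\Sigma\in L^p_\loc(\Omega)$ and $p>1$. Together with Zhu \cite{KOZ}, they have since allowed unbounded $K$.

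In these results the domain and the target have the same dimension. If the target is larger, the theorem is false: the quasiregular curves of Pankka need not be discrete \cite{Pan}. If the domain is larger, there is a classical model for what one may hope for. A non-constant holomorphic function of several variables is open, and by a theorem of Lelong \cite{Lel} its zero set, counted with multiplicity, is a closed positive current. Gromov calls a map $\R^m\to\R^n$ quasiconformal if it takes infinitesimal balls to ellipsoids of bounded eccentricity, and he asked which parts of the classical theory hold for such maps; see \cite{Zor1,Zor2}. This condition permits folds, so it cannot by itself imply Reshetnyak's theorem for Sobolev maps. One needs a substitute for the sign of the Jacobian, and we use a closed form for this purpose.

From now on, $m\ge n\ge2$, $k=m-n$, and $\Omega\subset\R^m$ is a domain. By a \emph{calibration} on $\Omega$ we mean a measurable $k$-form $\omega$ that has comass at most $1$ and is closed in the sense of distributions. We set
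\[
J_\omega f=\star(f^*\vol_n\wedge\omega),\qquad\text{where } f^*\vol_n=df_1\wedge\dots\wedge df_n .
\]

\begin{defn}\label{def:main}
Let $\omega$ be a calibration on $\Omega$, let $K\ge1$, and let $0\le\Sigma\in L^p_\loc(\Omega)$ with $m/n<p<\infty$. A map $f\in W^{1,n}_\loc(\Omega,\R^n)$ has a \emph{$(K,\Sigma)$-quasiregular value at $y_0\in\R^n$ with respect to $\omega$} if
\begin{equation}\label{eq:main}
|Df|^n\le KJ_\omega f+\Sigma|f-y_0|^n\quad\text{a.e.\ in }\Omega .
\end{equation}
If this holds with $\Sigma\equiv0$, then $f$ is \emph{$K$-quasiregular with respect to $\omega$}.
\end{defn}

For $m=n$ and $\omega\equiv1$ these are the usual notions. Several classes with $m>n$ and $\Sigma\equiv 0$ have also been studied. If $\omega_0$ is the K\"ahler form of $\C^l$ and $\omega=\omega_0^{l-1}/(l-1)!$, then $J_\omega f=|\partial f|^2-|\bar\partial f|^2$, and we obtain the solutions of the Beltrami inequality $|\bar\partial f|\le\varkappa|\partial f|$, $\varkappa<1$, in several complex variables. If $\R^m=(\R^n)^l$ and $J_\omega f$ is the sum of the $l$ partial Jacobians, we obtain the $\R^n$-valued case of Dairbekov's quasiregular mappings of several $n$-dimensional variables \cite{Dai}. Among them are all $W^{1,n}_\loc$-maps that are $K$-quasiregular in each variable separately, such as quaternion multiplication. Regularity and stability for classes of this kind were developed by Kopylov \cite{Kop}, Dairbekov \cite{Dai} and Egorov \cite{Ego}. The smooth solutions with $K=1$ are the Smith submersions of Iliashenko and Karigiannis \cite{IK}, whose fibers are calibrated away from the critical set. Finally, since $\omega$ is only measurable, the class of Definition \ref{def:main} is invariant under bi-Lipschitz changes of variables, up to the value of $K$.

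To state our main result, we need a local index on a fiber $Z=f^{-1}\{y_0\}$ of positive dimension. A $k$-dimensional subspace $P$ is a \emph{tangent plane} of $Z$ at $x\in Z$ if $\dist(x'-x,P)=o(|x'-x|)$ as $x'\to x$ in $Z$. In that case $x$ is an isolated point of $Z\cap(x+P^\perp)$. Given a unit $k$-vector $\tau$ orienting $P$, we orient $P^\perp$ so that $P^\perp\oplus P$ is positive. The \emph{local index} $i(x,f)$ is then the local degree at $x$ of the restriction of $f$ to $x+P^\perp$.

\begin{thm}\label{thm:single}
Suppose that $f\in W^{1,n}_\loc(\Omega,\R^n)$ has a $(K,\Sigma)$-quasiregular value at $y_0$ with respect to a calibration $\omega$. Then $f$ has a locally H\"older continuous representative. If $f\not\equiv y_0$, then $Z=f^{-1}\{y_0\}$ has the following properties.
\begin{enumerate}
\item[(i)] The set $Z$ is $k$-rectifiable, has locally finite $\cH^k$-measure, and has a tangent plane at $\cH^k$-a.e.\ point.
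\item[(ii)] The tangent planes have a measurable orientation $\tau$ such that $\langle\omega,\tau\rangle\ge1/K$ and $i(x,f)\ge1$ at $\cH^k$-a.e.\ $x\in Z$.
\item[(iii)] The current $T(\varphi)=\int_Z\langle\varphi,\tau\rangle\, i(\cdot,f)\,d\cH^k$ has no boundary in $\Omega$. For every ball $B$ of radius $r$ with $\overline{4B}\subset\Omega$,
\[
\int_{Z\cap B}i(\cdot,f)\,d\cH^k\le Cr^k\left(\log\frac{\sup_{4B}|f-y_0|}{\sup_{B}|f-y_0|}+r^{1-\frac m{np}}\|\Sigma\|_{L^p(4B)}^{1/n}\right)^{n-1},
\]
and the left side is at least $r^k/C$ if $B$ is centered on $Z$. Here $C=C(m,n,K,p)$.
\item[(iv)] If an open set $U\subset\Omega$ meets $Z$, then $f(U)$ is a neighborhood of $y_0$.
\end{enumerate}
\end{thm}

If $\omega$ is not continuous, then $\langle\omega,\tau\rangle$ means the weak$^*$ limit on $Z$ of $\langle\omega_\eps,\tau\rangle$, where $\omega_\eps$ are the mollifications of $\omega$. The existence of this limit is part of the claim.

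When $m=n$, a set of locally finite $\cH^0$-measure is discrete, and Theorem \ref{thm:single} is the main theorem of \cite{KO}, with a different proof. When $m>n$, the space $W^{1,n}$ is below the threshold of continuity, and the coarea formula gives information only on almost every fiber. The earlier descriptions of individual fibers that we know of concern lower order perturbations of the Cauchy--Riemann equations or of other smooth elliptic systems; see e.g.\ \cite{Bar,GR,Zha}. To our knowledge, (i)--(iii) are new even for the inequality $|\bar\partial f|\le\varkappa|\partial f|$ in $\C^2$. Neither $d\omega=0$ nor $p>m/n$ can be dropped; see Examples \ref{ex:fold} and \ref{ex:exponent}.

If $\Sigma\equiv0$, then Theorem \ref{thm:single} applies to all values at once. We write $T_y$ for the cycle carried by $f^{-1}\{y\}$, $\|T_y\|$ for its mass measure, and $\M$ for mass.

\begin{thm}\label{thm:all}
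Let $f\colon\Omega\to\R^n$ be non-constant and $K$-quasiregular with respect to a calibration. Then $f$ is open, and every fiber of $f$ satisfies {\rm(i)--(iii)}. The cycles $T_y$ depend weakly continuously on $y\in\R^n$, and their masses are locally bounded uniformly in $y$. Moreover,
\begin{equation}\label{eq:quasimin}
\|T_y\|(A)\le K\,\M(T_y\res A+\partial R)
\end{equation}
for every Borel set $A\Subset\Omega$ and every $(k+1)$-current $R$ with compact support in $\Omega$.
\end{thm}

In particular, for $K=1$ the singular fibers are also mass-minimizing integral cycles. Quasiminimality has the following converse, which describes our class without reference to $\omega$. The class consists of Gromov's quasiconformal maps whose fibers, taken together, are quasiminimal.

\begin{prop}\label{prop:intrinsic}
Let $f\in W^{1,n}_\loc(\Omega,\R^n)$ and $\Theta=f^*\vol_n$. Then $f$ is quasiregular with respect to some calibration if and only if there is $Q\ge1$ such that $|Df|^n\le Q|\Theta|$ a.e.\ and
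\[
\int_\Omega\phi|\Theta|\le Q\int_\Omega|\phi\Theta+d\lambda|
\]
for all $0\le\phi\in C_0^\infty(\Omega)$ and all smooth compactly supported $(n-1)$-forms $\lambda$.
\end{prop}

For Lipschitz maps we obtain a submersion theorem. In the terminology of \cite{BJLPS}, its first conclusion says that $f$ is a Lipschitz quotient map.

\begin{cor}\label{cor:lip}
Let $f\colon\R^m\to\R^n$ be $L$-Lipschitz, and suppose that $J_\omega f\ge1$ a.e.\ for a calibration $\omega$. Then $f(\B^m(x,r))\supset\B^n(f(x),cr)$ for all $x$ and $r$, and every fiber of $f$ is Ahlfors $k$-regular. The constants depend only on $m$, $n$ and $L$.
\end{cor}

Rickman's Picard theorem \cite[Chapter IV]{Ric} also extends. In particular, so does the Liouville theorem.

\begin{thm}\label{thm:picard}
There is $q=q(m,n,K)$ such that a non-constant map $f\colon\R^m\to\R^n$ which is $K$-quasiregular with respect to a calibration omits at most $q$ points.
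\end{thm}

One property shared by quasiregular maps and holomorphic functions does not extend. The local index of both is locally bounded, and neither can vanish to infinite order.

\begin{thm}\label{thm:order}
{\rm(a)} If $m\le n+1$, then in Theorem \ref{thm:single} the index is locally essentially bounded and $Z$ is locally Ahlfors $k$-regular.

{\rm(b)} If $m\ge2n$, then there is a non-constant Lipschitz map $f\colon\R^m\to\R^n$, quasiregular with respect to a calibration, such that $|f(x)|\le C\exp(-|x|^{-a})$ near the origin for some $a>0$. Its index on $f^{-1}\{0\}$ is not essentially bounded in any neighborhood of the origin.
\end{thm}

\subsection{Argument principle}

A section of a vector bundle has a zero set but no other level sets, and in a local frame its covariant derivative has a term of order zero. For this reason the single-value theorem is the one needed on manifolds.

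Let $X$ be a closed, connected, oriented Riemannian $m$-manifold with a smooth calibration $\omega$. Let $E\to X$ be an oriented Euclidean vector bundle of rank $n$ with a metric connection $\nabla$. For a section $s$, we put $J_\omega s=\star((\nabla s)_1\wedge\dots\wedge(\nabla s)_n\wedge\omega)$, where the components are taken in a positive orthonormal frame.

\begin{thm}\label{thm:argument}
Let $s\not\equiv0$ be a $W^{1,n}$-section of $E$ with $|\nabla s|^n\le KJ_\omega s+\Sigma|s|^n$ a.e., where $\Sigma\in L^p(X)$ and $p>m/n$. Then $s$ is continuous, and its zero set $Z$, weighted by the positive index $i(\cdot,s)$, is a rectifiable $k$-cycle Poincar\'e dual to the real Euler class $e(E)$. Moreover,
\[
\int_X e(E)\wedge\omega\le\int_Z i(\cdot,s)\,d\cH^k\le K\int_X e(E)\wedge\omega .
\]
In particular, $s$ has no zeros if $\int_X e(E)\wedge\omega=0$.
\end{thm}

For example, the theorem applies to sections of a Hermitian line bundle over an almost K\"ahler manifold that satisfy $|\bar\partial s|\le\varkappa|\partial s|+V|s|$, where $\varkappa<1$ and $V\in L^q(X)$ with $q>m$. The zero set is then a cycle with symplectic tangent planes. For smooth sections with $|\bar\partial s|<|\partial s|$ on $Z$, this is the starting point of Donaldson's construction \cite{Don}. Here no smoothness or transversality is assumed.

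\subsection{Structure of this paper}

We prove Theorems \ref{thm:single} and \ref{thm:all} in Sections \ref{sec:cont}--\ref{sec:finish}. The proof in \cite{KO} counts degrees on relatively compact components of $\{|f-y_0|<t\}$, which are not available when $m>n$. Instead, we first construct the cycle $T$ and then show that it accounts for the whole fiber.

Section \ref{sec:cont} proves continuity, and Section \ref{sec:log} proves that $|Df|/|f-y_0|$ lies in $L^{n-1}_\loc$. Here we follow Reshetnyak in treating $-\log|f-y_0|$ as a potential, with radial test functions as in \cite{OZ,KO} and Moser's iteration as in \cite{Tru}. In Section \ref{sec:cycle} we define $T$ by a formula of Poincar\'e--Lelong type. The error term of \eqref{eq:main} disappears in the limit that produces $T$, so $T$ is quasiminimizing and has a lower density bound. Section \ref{sec:index} shows that the support of $T$ is all of $Z$, and that its multiplicity is the local index.

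Section \ref{sec:other} contains the remaining proofs, except for that of Theorem \ref{thm:order}(b), which is given with the examples in Section \ref{sec:examples}.

\section{Continuity}\label{sec:cont}

In Sections \ref{sec:cont}--\ref{sec:index}, $f$ satisfies \eqref{eq:main} with $y_0=0$. We write $J=J_\omega f$, $Z=f^{-1}\{0\}$ and $B_t=\B^m(0,t)$, and $\alpha_n$ is the volume of the unit ball of $\R^n$. Unless we say otherwise, constants depend only on $m,n,K,p$. The letter $\eta$ always denotes a non-negative smooth function of compact support. Let
\[
\sigma=|y|^{-n}\sum_{i=1}^n(-1)^{i-1}y_i\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n .
\]
We define $\xi=f^*\sigma$ and $G=|Df|/|f|$ on $\Omega\setminus Z$, and let both vanish on $Z$. The forms $\xi$ and $f^*\vol_n$ are simple at a.e.\ point, and hence
\[
|\xi|\le G^{n-1},\qquad|d\phi\wedge\xi\wedge\omega|\le|\nabla\phi|G^{n-1},\qquad|J|\le|f^*\vol_n|\le|Df|^n .
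\]
Since $\omega$ is bounded and closed, smooth approximation gives
\begin{equation}\label{eq:null}
\int dg_1\wedge\dots\wedge dg_n\wedge\omega=0
\end{equation}
whenever $g_1,\dots,g_n\in W^{1,n}_\loc(\Omega)$ and one of them has compact support.

\begin{lemma}\label{lem:parts}
Let $\psi$ be piecewise $C^1$ on $(0,\infty)$, and suppose that $t^{1-n}\psi(t)$ extends to a Lipschitz function on $[0,\infty)$ vanishing at $0$. Then, for $\phi\in C_0^\infty(\Omega)$,
\begin{equation}\label{eq:parts}
\int_{\Omega\setminus Z}\phi\,\psi'(|f|)|f|^{1-n}J=-\int_{\Omega\setminus Z}\psi(|f|)\,d\phi\wedge\xi\wedge\omega .
\end{equation}
The same identity holds with any constant $k$-form in place of $\omega$.
\end{lemma}

\begin{proof}
Let $a(t)=t^{-n}\psi(t)$, so that $y\mapsto a(|y|)y$ is Lipschitz. We apply \eqref{eq:null} to the components of $f$, with $f_i$ replaced by $\phi\, a(|f|)f_i$, and sum over $i$. The sum of the $n$-forms vanishes a.e.\ on $Z$, and elsewhere it equals
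\[
\psi(|f|)\,d\phi\wedge\xi+\phi\,\bigl(|f|a'(|f|)+na(|f|)\bigr)f^*\vol_n .
\]
Since $ta'+na=t^{1-n}\psi'$, the claim follows.
\end{proof}

We have $J=0$ a.e.\ on each level set of $|f|$. Thus either one-sided derivative may be used at a corner of $\psi$.

\begin{lemma}\label{lem:cacc}
Let $\psi\ge0$ be continuous, monotone and piecewise $C^1$ on $(0,\infty)$, and suppose that $b(t)=t|\psi'(t)|$ is positive where $\psi$ is. Assume that \eqref{eq:parts} holds for $\phi=\eta^n$ and that $\eta^nb(|f|)G^n$ is integrable. Then
\[
\int\eta^n b(|f|)G^n\le(nK)^n\int|\nabla\eta|^n\frac{\psi(|f|)^n}{b(|f|)^{n-1}}+n\int\eta^nb(|f|)\Sigma,
\]
where all integrals are over the set where $f\ne0$ and $\psi(|f|)>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:main}, we have $G^n\le KJ/|f|^n+\Sigma$. Hence \eqref{eq:parts} gives
\[
\int\eta^nbG^n\le nK\int\eta^{n-1}|\nabla\eta|\,\psi\, G^{n-1}+\int\eta^nb\,\Sigma .
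\]
By Young's inequality, the first term on the right is at most
\[
\frac{n-1}n\int\eta^nbG^n+\frac{(nK)^n}{n}\int|\nabla\eta|^n\psi^nb^{1-n},
\]
and we absorb the first of these integrals into the left side.
\end{proof}

Let $p'=p/(p-1)$. As $p>m/n$, we can fix $\kappa>p'$ with $\kappa(m-n)<m$. Then $W^{1,n}_\loc\subset L^{n\kappa}_\loc$. We put $\nu=\kappa/p'>1$ and record Moser's iteration in the form that we need.

\begin{lemma}\label{lem:moser}
{\rm(a)} Let $0<s<t\le4$, $A\ge1$ and $\|V\|_{L^p(B_t)}\le1$. Suppose that $0\le v\le u$, that $v\in W^{1,n}_\loc(B_t)$, and that
\[
\int\eta^n|\nabla v|^n\le A\int(|\nabla\eta|^n+V\eta^n)u^n
\]
for all $\eta$ supported in $B_t$. Then $\|v^n\|_{L^\kappa(B_s)}\le CA(t-s)^{-n}\|u^n\|_{L^{p'}(B_t)}$.

{\rm(b)} Let $w\ge0$ be measurable, $\gamma_0\ne0$, and $0<s_0<t_0\le4$. Suppose that
\begin{equation}\label{eq:step}
\|w^\gamma\|_{L^\kappa(B_s)}\le\frac{A(1+|\gamma|)^{n+1}}{(t-s)^{n}}\|w^\gamma\|_{L^{p'}(B_t)}
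\end{equation}
whenever $s_0\le s<t\le t_0$ and $\gamma=\gamma_0\nu^j$, $j\ge0$. Then
\[
\|w^{\gamma_0}\|_{L^\infty(B_{s_0})}\le C\|w^{\gamma_0}\|_{L^{p'}(B_{t_0})},
\]
where $C$ depends also on $A,\gamma_0,s_0,t_0$.
\end{lemma}

\begin{proof}
For (a), take $0\le\eta\le1$ with $\eta=1$ on $B_s$ and $|\nabla\eta|\le2/(t-s)$. Apply Sobolev's inequality to $\eta v$, and then H\"older's inequality. For (b), let $t_j=s_0+2^{-j}(t_0-s_0)$, and let $N_j$ be the norm of $w^{\gamma_0}$ in $L^{p'\nu^j}(B_{t_j})$. Then $N_{j+1}\le C^{(j+1)\nu^{-j}}N_j$, and $\sum_j(j+1)\nu^{-j}<\infty$.
\end{proof}

\begin{lemma}\label{lem:cont}
The map $f$ has a locally H\"older continuous representative.
\end{lemma}

\begin{proof}
The change of variables $x\mapsto x_0+rx$ preserves \eqref{eq:main} and multiplies the $L^p$-norm of $\Sigma$ by $r^{n-m/p}$. We may thus assume that $\overline{B_4}\subset\Omega$ and $\|\Sigma\|_{L^p(B_4)}\le1$.

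For $\gamma\ge n$ and $L>0$, let $\psi(t)=t^n\min(t,L)^{\gamma-n}$. Then $n\psi\le b\le\gamma\psi$, and Lemmas \ref{lem:parts} and \ref{lem:cacc} apply. The function $v=\psi(|f|)^{1/n}$ satisfies $|\nabla v|^n\le(\gamma/n)^n\psi(|f|)G^n$. Hence Lemma \ref{lem:moser}(a) applies with $u=v$, $V=\Sigma$ and $A=C\gamma^{n+1}$. Letting $L\to\infty$, we get \eqref{eq:step} for $w=|f|$. Since $|f|^n\in L^{p'}(B_4)$, Lemma \ref{lem:moser}(b) shows that $f$ is bounded on $B_3$.

Next, let $v=(f_i-l)^+$ or $v=(l-f_i)^+$, where $l\in\R$. We use \eqref{eq:null} with $\eta^nv$ in place of $f_i$ and argue as in Lemma \ref{lem:cacc}. For $\eta\le1$ supported in $B_3$, this gives
\[
\int\eta^n|\nabla v|^n\le C\int|\nabla\eta|^nv^n+C\|f\|_{L^\infty(B_3)}^n\,|\{v>0\}\cap\spt\eta|^{1-1/p}.
\]
Since $1-1/p>1-n/m$, these inequalities say that $f_i$ belongs to a De Giorgi class. Bounded members of such a class are locally H\"older continuous \cite[Theorem 7.6]{Giu}.
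\end{proof}

We use the continuous representative from now on.

\section{Logarithmic estimates}\label{sec:log}

Assume that $\overline{B_4}\subset\Omega$ and that $f\not\equiv0$ on $B_4$. For any $\beta>\|\Sigma\|_{L^p(B_4)}^{1/n}$, we set
\begin{equation}\label{eq:w}
M=\sup_{B_4}|f|,\qquad w=\beta+\log\frac M{|f|},\qquad V=\frac\Sigma{\beta^n},\qquad I=\inf_{B_1}w .
\end{equation}
Then $\|V\|_{L^p(B_4)}\le1$, and on $B_4$ we have $\beta\le w\le\infty$ and $\Sigma\le Vw^n$. The constants below do not depend on $\beta$. We use test functions of the form $\psi(|f|)=h(w)$, for which $b(|f|)=|h'(w)|$. Only the values of $\psi$ on $(0,M]$ matter. Thus Lemma \ref{lem:parts} applies in $B_4$ whenever $h$ is Lipschitz and piecewise $C^1$ on $[\beta,\infty)$ and vanishes for large arguments.

\begin{lemma}\label{lem:super}
The set $Z\cap B_4$ has measure zero, and $\log w\in W^{1,n}_\loc(B_4)$. For $\gamma<n-1$ and $\eta$ supported in $B_4$,
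\begin{equation}\label{eq:super}
\int\eta^nw^{\gamma-n}G^n\le C\int\left(\frac{|\nabla\eta|^n}{(n-1-\gamma)^n}+V\eta^n\right)w^\gamma .
\end{equation}
Moreover, \eqref{eq:step} holds for $0<s<t\le4$ with $A=C(1+(n-1-\gamma)^{-n})$.
\end{lemma}

\begin{proof}
Let $\delta=\gamma-n+1<0$ and $h(w)=(w^\delta-L^\delta)^+$, where $L>\beta$. On $\{w<L\}$ we have $|h'|=|\delta|w^{\gamma-n}$ and $h^n/|h'|^{n-1}\le|\delta|^{1-n}w^\gamma$. Lemma \ref{lem:cacc} therefore gives \eqref{eq:super} with both integrals restricted to $\{w<L\}$.

Take first $\gamma=0$. The gradients of $\log\min(w,L)$ are then bounded in $L^n(B_t)$ for each $t<4$, uniformly in $L$. The functions themselves are uniformly bounded on a small ball where $f$ stays away from $0$. By Poincar\'e's inequality, they are bounded in $W^{1,n}(B_t)$. Hence $\log w\in W^{1,n}_\loc(B_4)$, and in particular $w<\infty$ a.e.

For general $\gamma$, we obtain \eqref{eq:super} by letting $L\to\infty$. We obtain \eqref{eq:step} by applying Lemma \ref{lem:moser}(a) to $u=v=\min(w,L)^{\gamma/n}$ and letting $L\to\infty$.
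\end{proof}

By rescaling, Lemma \ref{lem:super} shows that the interior of $Z$ has no boundary points in $\Omega$. Thus either $f\equiv0$, or $Z$ has measure zero.

\begin{lemma}\label{lem:weakH}
For $0<q<\kappa(n-1)$ we have $\|w\|_{L^q(B_{5/2})}\le C_qI$. Moreover, there is $q_1=q_1(m,n,p)>n-1$ such that $\|G\|_{L^{q_1}(B_2)}\le CI$.
\end{lemma}

\begin{proof}
For $x\in B_3$ and $\rho\le1/2$, inequality \eqref{eq:super} with $\gamma=0$ yields
\[
\int_{\B^m(x,\rho)}|\nabla\log w|^n\le C\rho^{m-n}+C\rho^{m-m/p}\le C\rho^{m-n}.
\]
So $\log w$ has bounded mean oscillation in $B_3$, with norm at most $C$. By the John--Nirenberg lemma, there is a constant $q_0>0$ with $\int_{B_3}w^{q_0}\int_{B_3}w^{-q_0}\le C$. Lemma \ref{lem:moser}(b) with $\gamma_0=-q_0/p'$ gives $I^{-q_0}\le C\int_{B_3}w^{-q_0}$. Hence $\|w\|_{L^{q_0}(B_3)}\le CI$.

Now choose $N$ with $q\nu^{-N}\le q_0$. We apply \eqref{eq:step} with $\gamma=q\nu^{-j}/\kappa<n-1$ for $j=N-1,\dots,0$, using radii that decrease from $3$ to $5/2$. This gives the first claim.

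For the second claim, let $0<\gamma<n-1<q_1<n$. By \eqref{eq:super} and the first claim,
\[
\int_{B_2}w^{\gamma-n}G^n\le C_\gamma\|w^\gamma\|_{L^{p'}(B_{5/2})}\le C_\gamma I^\gamma .
\]
We fix $\gamma$ and $q_1$ so close to $n-1$ that $q=(n-\gamma)q_1/(n-q_1)$ is less than $\kappa(n-1)$. Then
\[
\int_{B_2}G^{q_1}\le\left(\int_{B_2}w^{\gamma-n}G^n\right)^{q_1/n}\left(\int_{B_2}w^q\right)^{1-q_1/n}\le CI^{q_1}.\qedhere
\]
\end{proof}

\section{The preimage as a cycle}\label{sec:cycle}

In this section and the next, we assume that $f\not\equiv0$. By Lemma \ref{lem:weakH}, $G^{n-1}$ and $\xi$ are locally integrable in $\Omega$. We can hence define a $k$-current $T$ and a distribution $\mu$ by
\begin{equation}\label{eq:T}
T(\varphi)=\frac{(-1)^n}{n\alpha_n}\int\xi\wedge d\varphi,\qquad\mu(\phi)=-\frac1{n\alpha_n}\int d\phi\wedge\xi\wedge\omega .
\end{equation}
Clearly $T$ has no boundary. For $t>0$ we also define
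\[
T^t(\varphi)=\frac1{\alpha_nt^n}\int_{\{|f|<t\}}f^*\vol_n\wedge\varphi .
\]

\begin{lemma}\label{lem:positive}
We have $T^t\to T$ weakly as $t\to0$, and $\spt T\subset Z$. The distribution $\mu$ is a non-negative Radon measure, $\mu\le\|T\|\le K\mu$, and
\begin{equation}\label{eq:limsup}
\limsup_{t\to0}\frac1{\alpha_nt^n}\int_{\{|f|<t\}}\phi|Df|^n\le K\mu(\phi)\qquad\text{for }0\le\phi\in C_0^\infty(\Omega).
\end{equation}
For Borel sets $A\Subset\Omega$ we have
\begin{equation}\label{eq:trace}
\mu(A)=\lim_{\eps\to0}(T\res A)(\omega_\eps),
\end{equation}
and $T$ satisfies \eqref{eq:quasimin}.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:parts} with $\psi(s)=\min(s/t,1)^n$. By dominated convergence on the right side of \eqref{eq:parts},
\[
\lim_{t\to0}\frac1{\alpha_nt^n}\int_{\{|f|<t\}}\phi J=\mu(\phi).
\]
The same argument with constant forms in place of $\omega$ gives $T^t\to T$. Since $f$ is continuous, it follows that $\spt T\subset Z$.

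On $\{|f|<t\}$, inequality \eqref{eq:main} gives $t^{-n}|Df|^n\le Kt^{-n}J+\Sigma$. Since $Z$ has measure zero, the integral of $\phi\Sigma$ over this set tends to $0$. This proves \eqref{eq:limsup}. In particular, $\mu$ is non-negative, and is therefore a Radon measure. If the comass of $\varphi$ is pointwise at most $\phi$, then \eqref{eq:limsup} gives $|T(\varphi)|\le K\mu(\phi)$. Hence $\|T\|\le K\mu$.

The mollified forms $\omega_\eps$ are closed, have comass at most $1$, and converge to $\omega$ a.e. Thus
\[
T(\phi\,\omega_\eps)=-\frac1{n\alpha_n}\int d\phi\wedge\xi\wedge\omega_\eps\longrightarrow\mu(\phi).
\]
It follows that $\mu\le\|T\|$. Approximating the characteristic function of $A$ in $L^1(\|T\|)$, we get \eqref{eq:trace}. Finally, $\partial R(\omega_\eps)=0$ for small $\eps$, so
\[
\|T\|(A)\le K\mu(A)=K\lim_{\eps\to0}(T\res A+\partial R)(\omega_\eps)\le K\,\M(T\res A+\partial R).\qedhere
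\]
\end{proof}

We call a current an \emph{integral cycle} if it is rectifiable with integer multiplicities, has locally finite mass, and has no boundary. We use three theorems of Federer and Fleming; see \cite[27.3, 28.5, 30.1]{Sim}.
\begin{itemize}
\item \emph{Closure.} A weak limit of integral cycles with bounded masses is an integral cycle.
\item \emph{Slicing.} If $T$ is an integral $k$-cycle and $k\ge1$, then for a.e.\ $r$ the current $\partial(T\res\B^m(x,r))$ is an integral cycle of mass at most $\frac{d}{dr}\|T\|(\B^m(x,r))$.
\item \emph{Isoperimetric inequality.} If $k\ge2$, then an integral $(k-1)$-cycle $S$ supported in a closed ball bounds a current in that ball of mass at most $C\,\M(S)^{k/(k-1)}$.
\end{itemize}

The next lemma is an instance of the rectifiability of distributional Jacobians of sphere-valued maps \cite{JS,ABO}. In our situation it has a short proof.

\begin{lemma}\label{lem:integral}
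The current $T$ is an integral cycle.
\end{lemma}

\begin{proof}
Fix a ball $B\Subset\Omega$, let $f_\eps$ be the mollifications of $f$, and let $\xi_{\eps,y}=(f_\eps-y)^*\sigma$. Suppose that $y$ is a regular value of $f_\eps$. By Stokes' theorem, the first formula in \eqref{eq:T} with $\xi_{\eps,y}$ in place of $\xi$ gives the integral cycle $S_{\eps,y}$ of integration over the oriented manifold $B\cap f_\eps^{-1}\{y\}$. For fixed $t$ and small $\eps$, the coarea formula gives
\[
\frac1{\alpha_nt^n}\int_{|y|<t}\M(S_{\eps,y})\,dy\le\frac1{\alpha_nt^n}\int_{B\cap\{|f|<2t\}}|Df_\eps|^n .
\]
By \eqref{eq:limsup}, the right side stays bounded if we let first $\eps\to0$ and then $t\to0$.

We claim that also
\begin{equation}\label{eq:approx}
\lim_{t\to0}\limsup_{\eps\to0}\frac1{\alpha_nt^n}\int_{|y|<t}\|\xi_{\eps,y}-\xi\|_{L^1(B)}\,dy=0 .
\end{equation}
For fixed $t$, the map $z\mapsto\sigma(z-\cdot)$ is bounded and uniformly continuous from $\R^n$ to $L^1(\B^n(0,t))$. Moreover, $f_\eps\to f$ uniformly on $B$, and the minors of $Df_\eps$ of order $n-1$ converge in $L^1(B)$. We may therefore replace $\xi_{\eps,y}$ by $(f-y)^*\sigma$ in \eqref{eq:approx}. For $z\ne0$, the average of $|\sigma(z-y)-\sigma(z)|$ over $|y|<t$ is at most $C|z|^{1-n}$, and it tends to $0$ with $t$. Since $G^{n-1}\in L^1(B)$, dominated convergence proves \eqref{eq:approx}.

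By Sard's theorem and Chebyshev's inequality, there are $\eps_j$ and regular values $y_j$ such that the masses of $S_{\eps_j,y_j}$ are bounded and $\xi_{\eps_j,y_j}\to\xi$ in $L^1(B)$. Then $S_{\eps_j,y_j}\to T$ in $B$, and the closure theorem applies.
\end{proof}

\begin{lemma}\label{lem:lower}
If $x\in\spt T$ and $0<r<\dist(x,\partial\Omega)$, then $\|T\|(\B^m(x,r))\ge r^k/C$.
\end{lemma}

\begin{proof}
Let $T'=T\res\B^m(x,r)$ and $v(r)=\M(T')>0$. If $k=0$, then $v(r)\ge1$ by Lemma \ref{lem:integral}, so let $k\ge1$. If $S$ is supported in the closed ball and $\partial S=\partial T'$, then $S-T'$ is the boundary of its cone with vertex $x$. Hence $v(r)\le K\,\M(S)$ by \eqref{eq:quasimin}.

In particular, $\partial T'\ne0$. If $k=1$, slicing then gives $v'(r)\ge\M(\partial T')\ge1$ for a.e.\ $r$. If $k\ge2$, slicing and the isoperimetric inequality give $v\le C(v')^{k/(k-1)}$ a.e. In both cases $(v^{1/k})'\ge1/C$ a.e., and the claim follows because $v$ is non-decreasing.
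\end{proof}

\section{Positivity of the index}\label{sec:index}

\subsection{Zero multiplicity}

So far, nothing prevents $Z$ from having parts that $T$ does not see; for instance, $T$ could vanish while $Z$ is non-empty. We now exclude this. The step corresponds to the exclusion of degree zero in \cite{KO}.

\begin{lemma}\label{lem:harnack}
In the setting of \eqref{eq:w}, suppose that $\mu(B_4)=0$. Then $\sup_{B_1}w\le CI$.
\end{lemma}

\begin{proof}
Let $\gamma>n-1$, $\delta=\gamma-n+1$ and $L>\beta$. Define $h$ by $h(0)=0$ and
\[
h'(t)=t^{\delta-1}\min(1,L/t)^{\delta n/(n-1)} .
\]
Then $h(t)\le(n/\delta)\min(t,L)^\delta$, and consequently
\begin{equation}\label{eq:h}
h(t)^n/h'(t)^{n-1}\le(n/\delta)^nt^\gamma .
\end{equation}
Also $h'(t)\le L^{\delta n/(n-1)}t^{-1-\delta/(n-1)}$. Hence $h'(w)G^n\in L^1(B_2)$, by \eqref{eq:super} with the exponent $n-1-\delta/(n-1)$ and by Lemma \ref{lem:weakH}.

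Let $\phi\in C_0^\infty(B_2)$. Lemma \ref{lem:parts}, applied to $h(\min(w,N))-h(N)$, gives
\[
\int_{\{w<N\}}\phi\,h'(w)\frac J{|f|^n}=\int h(\min(w,N))\,d\phi\wedge\xi\wedge\omega+n\alpha_nh(N)\mu(\phi).
\]
The last term vanishes by assumption. Since $h$ is bounded, we may let $N\to\infty$ by dominated convergence. Thus \eqref{eq:parts} holds for $\psi(|f|)=h(w)$, although this function does not vanish at $Z$. Lemma \ref{lem:cacc} and \eqref{eq:h} now give
\[
\int_{\{w<L\}}\eta^nw^{\gamma-n}G^n\le C\int(\delta^{-n}|\nabla\eta|^n+V\eta^n)w^\gamma
\]
for $\eta$ supported in $B_2$.

Fix $\gamma_0$ with $n-1<\gamma_0<\nu(n-1)$. We apply Lemma \ref{lem:moser}(a) to $v=\min(w,L)^{\gamma/n}$ and $u=w^{\gamma/n}$, and let $L\to\infty$. This gives \eqref{eq:step} for all $\gamma\ge\gamma_0$ and $t\le2$, with $A=C$. Since $\gamma_0p'<\kappa(n-1)$, Lemmas \ref{lem:moser}(b) and \ref{lem:weakH} yield
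\[
\|w\|_{L^\infty(B_1)}\le C\|w\|_{L^{\gamma_0p'}(B_2)}\le CI .
\]
Finally, $w$ is continuous as a map into $(0,\infty]$, so the bound holds at every point of $B_1$.
\end{proof}

\begin{cor}\label{cor:support}
We have $Z=\spt T$. The set $Z$ is $k$-rectifiable, and
\[
T(\varphi)=\int_Z\langle\varphi,\tau\rangle\,\theta\,d\cH^k
\]
for a measurable orientation $\tau$ of $Z$ and a locally integrable function $\theta\colon Z\to\{1,2,\dots\}$.
\end{cor}

\begin{proof}
If $x\notin\spt T$, then $\mu$ vanishes near $x$. Lemma \ref{lem:harnack}, rescaled to a small ball about $x$, shows that $w(x)<\infty$. Thus $x\notin Z$, and $Z=\spt T$.

Lemma \ref{lem:lower} now holds at every point of $Z$. By the usual covering argument, $\cH^k(A)\le C\|T\|(A)$ for all Borel sets $A\subset Z$. Hence the rectifiable set that carries the integral cycle $T$ contains $\cH^k$-almost all of $Z$.
\end{proof}

\subsection{Multiplicity and degree}

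It remains to give $\theta$ its topological meaning.

\begin{lemma}\label{lem:degree}
At $\cH^k$-a.e.\ $x\in Z$, the plane $P$ spanned by $\tau(x)$ is a tangent plane of $Z$, and $i(x,f)=\theta(x)$.
\end{lemma}

\begin{proof}
At a.e.\ point $x$ of a rectifiable current, the blow-ups of $\|T\|$ converge to $\theta(x)\cH^k\res P$, and those of $T$ converge to $\theta(x)$ times the oriented plane $P$; see \cite[Section 11]{Sim}. Fix such a point, say $x=0$.

Suppose that $x_j\to0$ in $Z\setminus\{0\}$ and $\dist(x_j,P)\ge2\delta|x_j|$ for some $\delta>0$. By Lemma \ref{lem:lower}, the ball $\B^m(x_j,\delta|x_j|)$ has mass at least $(\delta|x_j|)^k/C$. The limit of the blow-ups then charges a compact set disjoint from $P$, which is impossible. Thus $P$ is a tangent plane.

We use positive orthonormal coordinates $(z,\zeta)\in P^\perp\times P$. For small $r$, the map $f$ has no zeros on the compact set $\{r/2\le|z|\le r,\ |\zeta|\le r\}$. Hence the degree of $f(\cdot,\zeta)$ at $0$ with respect to $D=\{|z|<r\}$ is the same for all $|\zeta|\le r$. Taking $\zeta=0$, we see that it equals $i(0,f)$.

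Let $t$ be smaller than the minimum of $|f|$ on this compact set. For a.e.\ $\zeta$, the map $f(\cdot,\zeta)$ is continuous and of class $W^{1,n}$, so the integral formula for the degree gives
\[
\int_{D\cap\{|f(\cdot,\zeta)|<t\}}\det D_zf(z,\zeta)\,dz=\alpha_nt^n\,i(0,f).
\]
Choose $\chi\in C_0^\infty(\B^n)$ equal to $1$ on $\{|z|\le1/2\}$, and $\phi\in C_0^\infty(\B^k)$ with integral $1$. Let $\varphi_r=\chi(z/r)\phi(\zeta/r)\,d\zeta_1\wedge\dots\wedge d\zeta_k$. By Fubini's theorem, $T^t(\varphi_r)=r^ki(0,f)$ for all small $t$. Hence $r^{-k}T(\varphi_r)=i(0,f)$. As $r\to0$, the left side tends to $\theta(0)$.
\end{proof}

\section{Reshetnyak's theorem in several variables}\label{sec:finish}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Continuity is Lemma \ref{lem:cont}. Assume that $y_0=0$ and $f\not\equiv0$. Corollary \ref{cor:support} and Lemma \ref{lem:degree} give (i) and the positivity of the index. They also identify the current in (iii) with the cycle \eqref{eq:T}. By \eqref{eq:trace}, the bounded functions $\langle\omega_\eps,\tau\rangle$ converge locally weakly$^*$ to $d\mu/d\|T\|$, which is at least $1/K$. This proves (ii).

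The lower bound in (iii) is Lemma \ref{lem:lower}. For the upper bound, we rescale so that $B=B_1$. Using a cutoff function in \eqref{eq:T} and then Lemma \ref{lem:weakH}, we get
\[
\|T\|(B_1)\le K\mu(B_1)\le C\int_{B_2}G^{n-1}\le C\left(\beta+\log\frac{\sup_{B_4}|f|}{\sup_{B_1}|f|}\right)^{n-1}.
\]
We let $\beta$ decrease to $\|\Sigma\|_{L^p(B_4)}^{1/n}$ and scale back.

Finally, suppose that an open set $U$ meets $Z$. Then $\|T\|(U)>0$, so $U$ contains a point $x$ where Lemma \ref{lem:degree} holds. On a small $n$-disk $D\subset U\cap(x+P^\perp)$ centered at $x$, the map $f$ has positive degree at $0$. Hence $f(D)$ contains a neighborhood of $0$, which proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Theorem \ref{thm:single} applies at every $y$ with $\Sigma\equiv0$ and, say, $p=m$. Hence $f$ is open, and \eqref{eq:quasimin} holds by Lemma \ref{lem:positive}. If $\overline{4B}\subset\Omega$, then for all $y\in\R^n$,
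\[
\frac{\sup_{4B}|f-y|}{\sup_B|f-y|}\le1+\frac{2\diam f(4B)}{\diam f(B)}<\infty .
\]
So (iii) bounds $\|T_y\|(B)$ uniformly in $y$. By Lemma \ref{lem:weakH}, the forms $(f-y)^*\sigma$ are also bounded in $L^{q_1/(n-1)}(B)$ uniformly in $y$. As $y\to y_0$, they converge to $(f-y_0)^*\sigma$ a.e., because $f^{-1}\{y_0\}$ has measure zero. They therefore converge in $L^1(B)$, and $T_y\to T_{y_0}$ by \eqref{eq:T}.
\end{proof}

\section{Other proofs}\label{sec:other}

We begin with Proposition \ref{prop:intrinsic}. Its proof is a separation argument of the kind used for foliations by Sullivan \cite{Sul} and by Harvey and Lawson \cite{HL}.

\begin{proof}[Proof of Proposition \ref{prop:intrinsic}]
If $f$ is $K$-quasiregular with respect to $\omega$, then $|\Theta|\le|Df|^n\le KJ_\omega f\le K|\Theta|$. Hence
\[
\int\phi|\Theta|\le K\int(\phi\Theta+d\lambda)\wedge\omega\le C\int|\phi\Theta+d\lambda| .
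\]
For the converse, we may assume that $\Theta\not\equiv0$. The forms $\phi\Theta+d\lambda$ with $\phi\ge0$ and $\int\phi|\Theta|=Q$ make up a convex set that does not meet the open unit ball of $L^1$. By the Hahn--Banach theorem, there is a measurable $k$-form $\omega$ with $|\omega|\le1$ and $\int(\phi\Theta+d\lambda)\wedge\omega\ge1$ on this set. Since $\lambda$ ranges over a linear space, $\omega$ is closed. Since $\phi$ is arbitrary, $J_\omega f\ge|\Theta|/Q\ge|Df|^n/Q^2$ a.e.
\end{proof}

The next two proofs use Lemma \ref{lem:harnack} in the following form. Let $f\colon\R^m\to\R^n$ be $K$-quasiregular with respect to a calibration, let $y\notin f(\overline{4B})$, and let $u=\log|f-y|$. If $v=c-u$ or $v=u-c$ is non-negative on $4B$, where $c\in\R$, then
\begin{equation}\label{eq:harnack}
\sup_Bv\le\Lambda\inf_Bv,\qquad\Lambda=\Lambda(m,n,K)>1 .
\end{equation}
For $c-u$ this is Lemma \ref{lem:harnack}, as $\beta>0$ is arbitrary. For $u-c$ we apply the lemma to $\iota\circ(f-y)$, where $\iota$ is a sense-preserving M\"obius transformation with $|\iota(z)|=1/|z|$.

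\begin{proof}[Proof of Corollary \ref{cor:lip}]
The map $f$ is $L^n$-quasiregular with respect to $\omega$. Let $B=\B^m(x,r)$ and $y\in\R^n$, and let $\eta$ be a standard cutoff function for $B$. By \eqref{eq:null},
\[
\frac{r^m}C\le\int\eta J_\omega f=-\int(f_1-y_1)\,d\eta\wedge df_2\wedge\dots\wedge df_n\wedge\omega\le Cr^{m-1}\sup_B|f-y| .
\]
Hence $M=\sup_{4B}|f-y|$ satisfies $r/C\le M\le\sup_B|f-y|+4Lr\le C\sup_B|f-y|$.

If $y\notin f(\overline{4B})$, then \eqref{eq:harnack} gives $\log(M/|f(x)-y|)\le C$, so $|f(x)-y|\ge r/C$. This proves the first claim. Next, Theorem \ref{thm:single}(iii) shows that $\|T_y\|(B)$ is comparable to $r^k$ when $f(x)=y$. The index is a.e.\ the density of $\|T_y\|$, so it lies between $1$ and $C$. The fibers are thus Ahlfors regular.
\end{proof}

Given \eqref{eq:harnack}, the Picard theorem follows from the argument of Lewis \cite{Lew}, which we include.

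\begin{proof}[Proof of Theorem \ref{thm:picard}]
Suppose that $f$ omits the distinct points $a_1,\dots,a_q$, and let $u_j=\log|f-a_j|$ and $u=u_1$. There is $\lambda>0$ such that $|u_j^+-u^+|\le\lambda$ for all $j$, and such that the sets $\{u_j<-\lambda\}$ are disjoint. Since $f$ is open, $u$ is not constant. By \eqref{eq:harnack}, it is unbounded from above and from below. In particular, $E=\{u=0\}$ is non-empty.

For large $R$, let $\delta(x)=(R-|x|)/20$, and let $S$ be the supremum of $u$ over the union of the balls $\B^m(x,\delta(x))$ with $x\in E\cap B_R$. Then $S\to\infty$ as $R\to\infty$. Choose one of these balls, $B=\B^m(x,r)$, with $\sup_Bu\ge S/2$.

We claim that $u\le CS$ on $5B$. Let $x'\in5B$ satisfy $u(x')>0$, and let $z$ be a point of $E$ nearest to $x'$. Then $|x'-z|\le5r$ and $\delta(z)\ge r/2$. If $|x'-z|<r/2$, then $u(x')\le S$. Otherwise, we use that $u>0$ on $\B^m(x',|x'-z|)$. A bounded number of applications of \eqref{eq:harnack} compares $u(x')$ with the value of $u$ at the point of the segment $[x',z]$ at distance $r/4$ from $z$. That value is at most $S$, and the claim follows.

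For every $j$, we now have
\[
u_j(x)\le\lambda,\qquad\sup_Bu_j\ge S/2-\lambda,\qquad\sup_{5B}u_j\le CS+\lambda .
\]
Let $\eps=1/(4\Lambda)$. If $u_j\ge-\eps S$ on $4B$, then \eqref{eq:harnack} gives $S/2-\lambda\le\Lambda\lambda+S/4$, which is false for large $R$. Hence $u_j(x_j)<-\eps S$ at some $x_j\in4B$.

Let $s(\rho)=\sup_{\B^m(x_j,\rho)}u_j-u_j(x_j)$. Applying \eqref{eq:harnack} to $\sup_{\B^m(x_j,4\rho)}u_j-u_j$, we get $s(\rho)\le(1-1/\Lambda)s(4\rho)$. With $\vartheta=(1-1/\Lambda)^l$, it follows that
\[
u_j\le-(1-\vartheta)\eps S+\vartheta(CS+\lambda)\qquad\text{on }\B^m(x_j,4^{-l}r).
\]
For a suitable $l=l(m,n,K)$ and large $R$, the right side is less than $-\lambda$. These $q$ balls are then disjoint subsets of $5B$, and so $q\le(5\cdot4^l)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}(a)]
The case $k=0$ is clear, so let $k=1$. In a ball $2B\Subset\Omega$, we can write $\omega=dg$ with $g$ a $1$-Lipschitz function. Fix $0\le\phi\in C_0^\infty(2B)$ with $\phi=1$ on $B$. Given $\B^m(x,r)\subset B$, choose a smooth non-decreasing $\Psi$ with $|\Psi|\le2r$ and $\Psi'=1$ on $[g(x)-r,g(x)+r]$.

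The current $T$ vanishes on $d(\phi\,\Psi(g_\eps))$, so $T(\phi\,\Psi'(g_\eps)\omega_\eps)=-T(\Psi(g_\eps)d\phi)$. We let $\eps\to0$, using \eqref{eq:trace} and the uniform convergence of $g_\eps$. This gives
\[
\|T\|(\B^m(x,r))\le K\int\phi\,\Psi'(g)\,d\mu\le2Kr\int|\nabla\phi|\,d\|T\| .
\]
The index is a.e.\ the density of $\|T\|$, so it is essentially bounded on $Z\cap B$. Ahlfors regularity then follows from Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:argument}]
Take a positive $(1+\eps)$-bi-Lipschitz chart and a positive orthonormal frame of $E$ over it. Then $s$ becomes a map $f$ with $|\nabla s-df|\le C|f|$, where constants may now depend on the geometric data. By Young's inequality, $f$ satisfies \eqref{eq:main} at $y_0=0$, with the calibration $(1+\eps)^{-k}\omega$, with $C_\eps(1+|\Sigma|)$ in place of $\Sigma$, and with a constant $K_\eps$ that tends to $K$ as $\eps\to0$. Since $X$ is connected, Theorem \ref{thm:single} shows that $s$ is continuous and vanishes on no open set. It also gives a cycle $T$ in each chart.

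Let $\Phi$ be a Thom form of $E$ that is supported in the unit ball bundle and restricts to a fixed radial form $\rho(|y|)\vol_n$ on each fiber; see \cite{MQ}. Locally,
\[
(s/t)^*\Phi=t^{-n}\rho(|f|/t)f^*\vol_n+\Xi_t,
\]
where $\Xi_t$ collects the terms with fewer than $n$ fiber differentials. The form $\Xi_t$ vanishes where $|f|>t$, and elsewhere
\[
|\Xi_t|\le C\sum_{j<n}(|Df|/t)^j\le C(1+G^{n-1})\quad\text{a.e.}
\]
Hence $\Xi_t\to0$ in $L^1_\loc$ as $t\to0$. As a current, the main term equals $-\alpha_n\int_0^1\rho'(a)a^nT^{at}\,da$. It converges to $T$, since $-\alpha_n\int_0^1\rho'(a)a^n\,da=1$.

Thus the local cycles are restrictions of the global cycle $T=\lim_{t\to0}(s/t)^*\Phi$. In particular, the index a.e.\ does not depend on the chart. Approximating $s$ by smooth sections, uniformly and in $W^{1,n}$, we see that $\int_X(s/t)^*\Phi\wedge\varphi=\int_Xe(E)\wedge\varphi$ for all smooth closed $k$-forms $\varphi$. So $T$ is dual to $e(E)$, and $T(\omega)=\int_Xe(E)\wedge\omega$. Letting $\eps\to0$ in (ii) gives $1/K\le\langle\omega,\tau\rangle\le1$ a.e.\ on $Z$, which proves the two inequalities. If $T(\omega)=0$, then $T=0$, and $Z=\spt T$ is empty.
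\end{proof}

\section{Examples}\label{sec:examples}

We first show that both hypotheses of Theorem \ref{thm:single} are needed.

\begin{ex}\label{ex:fold}
The fold $f(x)=(|x_1|,x_2,\dots,x_n)$ on $\R^m$ is not open. It satisfies $|Df|^n=J_\omega f$ a.e.\ for $\omega=\operatorname{sgn}(x_1)\,dx_{n+1}\wedge\dots\wedge dx_m$. This form has comass $1$, but it is not closed.
\end{ex}

\begin{ex}\label{ex:exponent}
We adapt an example from \cite{KO}. On $\B^m(0,1/2)$, let $f(x)=(1/\log(1/|x|),0,\dots,0)$. Then $J_\omega f\equiv0$ for every $\omega$, and $|Df|^n=\Sigma|f|^n$ with $\Sigma=(|x|\log(1/|x|))^{-n}\in L^{m/n}$. The zero set of $f$ is one point, and the image of $f$ has no interior. Thus Theorem \ref{thm:single} fails for $p=m/n$.
\end{ex}

The last example proves Theorem \ref{thm:order}(b). We build a map that is a linear projection near infinity but has a multiple zero near the origin, and then insert it into itself at infinitely many scales.

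\begin{ex}\label{ex:order}
It suffices to treat $m=2n$. In higher dimensions, we let $f$ be independent of the additional variables and wedge $\omega$ with their volume form. We write $x=(z,\zeta)\in\R^n\times\R^n$ and $d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_n$.

\emph{Step 1: a power map.} We recall a construction of Mayer \cite{May}. Identify $\mathbb{S}^{n-1}$, by a bi-Lipschitz map, with two copies of $[0,1]^{n-1}$ glued along their boundaries. This is the quotient of $\R^{n-1}$ by the sense-preserving part of the group generated by reflections in the faces of the cube. Multiplication by $2$ descends to a sense-preserving Lipschitz map $q$ of the sphere, of degree $2^{n-1}$. The singular values of the derivative of the iterate $q^j$ are a.e.\ comparable to $2^j$, uniformly in $j$. Put
\[
Q(z)=|z|\,q(z/|z|),\qquad P(z)=|z|\,Q(z).
\]
Then $Q$ is Lipschitz and $\det DQ\ge c>0$ a.e. The iterates of $P$ are given by $P^j(z)=|z|^{2^j}q^j(z/|z|)$. All singular values of $DP^j(z)$ are comparable to $2^j|z|^{2^j-1}$, so the maps $P^j$ are quasiregular with a common constant.

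\emph{Step 2: the building block.} We construct $L>4$, a Lipschitz map $g\colon\R^{2n}\to\R^n$, and a bounded closed $n$-form $\omega'$ such that
\begin{itemize}
\item $|g(x)|\le|x|$, and $|Dg|^n\le CJ_{\omega'}g$ and $Dg\ne0$ a.e.;
\item $g(x)=P(z)$ for $|x|\le1$, and $g(x)=z$ for $|x|\ge4$;
\item $\omega'=d\zeta$ for $|x|<1$ and for $|x|>L$.
\end{itemize}
Let $\vartheta=\vartheta(|x|)$ be a smooth function equal to $0$ for $|x|\le3$ and to $\pi/2$ for $|x|\ge4$. The map
\[
H(z,\zeta)=(z\cos\vartheta+\zeta\sin\vartheta,\ \zeta\cos\vartheta-z\sin\vartheta)
\]
is bi-Lipschitz, and it preserves orientation and $|x|$. Let
\[
F=(F_1,F_2)=H^{-1}\circ(Q\times\mathrm{id})\circ H .
\]
Then $F$ is Lipschitz, $|F(x)|=|x|$, and $\det DF\ge c>0$ a.e. Moreover,
\[
F(z,\zeta)=(Q(z),\zeta)\ \text{ for }|x|\le3,\qquad F(z,\zeta)=(z,Q(\zeta))\ \text{ for }|x|\ge4 .
\]
The form $\omega''=F_2^*\vol_n$ is bounded and closed, and $J_{\omega''}F_1=\det DF\ge c$.

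We first correct the form near infinity, where it equals $Q^*d\zeta$. Let $\lambda=\zeta_1\,d\zeta_2\wedge\dots\wedge d\zeta_n$. Let $\chi$ be $0$ for $|x|\le4$, be $1$ for $|x|\ge L$, and equal $\log(|x|/4)/\log(L/4)$ in between. Set
\[
\omega'=\omega''+d\bigl(\chi\,(\lambda-Q^*\lambda)\bigr),
\]
where $Q$ acts on the variable $\zeta$. We have $|\lambda-Q^*\lambda|\le C|x|$. Hence, for $|x|>4$,
\[
\omega'=\bigl(\chi+(1-\chi)\det DQ(\zeta)\bigr)\,d\zeta+O\bigl(1/\log(L/4)\bigr).
\]
Since $F_1=z$ there, we can fix $L$ so large that $J_{\omega'}F_1$ has a positive lower bound a.e.\ in $\R^{2n}$.

We then correct the map near the origin. Let $\delta(\zeta)=\min(1,2-|\zeta|)$ and $U=\{|z|<\delta(\zeta)\}\subset B_3$. Put $g=P(z)/\delta(\zeta)$ in $U$ and $g=F_1$ elsewhere. The two definitions match continuously on $\partial U$. In $U$ we have $\omega'=d\zeta$, the singular values of $D_zg$ are comparable to $|z|/\delta\le1$, and $|D_\zeta g|\le(|z|/\delta)^2$. Hence $g$ has the listed properties.

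\emph{Step 3: iteration.} For $j\ge0$, let $A_j=\{L^{-j}\le|x|\le L^{1-j}\}$ and $c_j=L^{2-2^{j+1}}$. Define
\[
f(x)=c_jP^j\bigl(g(L^jx)\bigr)\qquad\text{for }x\in A_j,
\]
and let $f(x)=z$ for $|x|\ge L$ and $f(0)=0$. On $|x|=L^{-j}$, the formulas for $A_j$ and $A_{j+1}$ give $c_jP^{j+1}(L^jz)$ and $c_{j+1}L^{2^{j+1}}P^{j+1}(L^jz)$, which are equal. On $A_j$ we have
\[
|f|\le L^{2-2^j},\qquad|Df|\le C(2L)^jL^{2-2^j}.
\]
Hence $f$ is Lipschitz, and $|f(x)|\le L^2\exp(-|x|^{-a})$ for $|x|\le L$, where $a=\log2/\log L$.

Let $\omega_j$ be the form whose coefficients at $x$ are those of $\omega'-d\zeta$ at $L^jx$. It is closed and supported in $A_j$, so $\omega=d\zeta+\sum_j\omega_j$ is bounded and closed. Since $Dg$ has rank $n$ a.e., preimages of null sets under $g$ are null, and the chain rule applies. On $A_j$ it gives
\[
J_\omega f(x)=(c_jL^j)^n\det DP^j\bigl(g(L^jx)\bigr)\,(J_{\omega'}g)(L^jx).
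\]
The maps $P^j$ are quasiregular with a common constant, so $|Df|^n\le CJ_\omega f$ with $C$ independent of $j$. Thus $f$ is quasiregular with respect to a positive multiple of $\omega$ that is a calibration.

Finally, $f=c_jP^j(L^jz)$ for $4L^{-j}<|x|<L^{1-j}$. On this part of the plane $\{z=0\}$, the index of $f$ is $2^{j(n-1)}$. This completes the proof of Theorem \ref{thm:order}(b).
\end{ex}

The calibration in Example \ref{ex:order} is discontinuous at the origin. We do not know whether a solution can vanish to infinite order when $\omega$ is constant, for instance when $|\bar\partial f|\le\varkappa|\partial f|$ in $\C^2$. Theorem \ref{thm:order} also leaves the range $n+2\le m<2n$ untreated.

\end{document}
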